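\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\CH}{CH}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}

\title[Quasi-Fuchsian surfaces, parabolics, and the limit set]{Closed quasi-Fuchsian surfaces, parabolics, and the limit set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Kleinian groups contain a closed quasi-Fuchsian surface subgroup, answering a question of Agol. For a finitely generated group, the criterion is read off from a compact core and its parabolic locus. For a geometrically finite group, such a subgroup exists if and only if the conical limit set contains a nondegenerate continuum.
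\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a Kleinian group, that is, a discrete subgroup of $\mathrm{PSL}_2(\mathbb C)$. A \emph{closed quasi-Fuchsian subgroup} of $\Gamma$ is a convex cocompact subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least two. In this paper we give a necessary and sufficient condition for $\Gamma$ to have one.

\smallskip
The model case is that of a lattice, where the answer is always yes. This is due to Kahn--Markovic \cite{KM} when $\Gamma$ is cocompact and to Masters--Zhang \cite{MZ1,MZ2} when it is not. Other constructions in the cusped case were given by Baker--Cooper \cite{BC15}, Cooper--Futer \cite{CF}, and Kahn--Wright \cite{KW}. A convex cocompact group of infinite covolume is also well understood: unless it is virtually free, one finds a surface by compressing the boundary of a compact core.

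When $\Gamma$ has both infinite covolume and parabolics, neither source of surfaces is available. Every boundary component of the core may carry a parabolic, and some groups contain closed surface subgroups but no quasi-Fuchsian ones. Agol asked which Kleinian groups admit closed quasi-Fuchsian subgroups, and singled out the presence of parabolics as the difficulty \cite[Problem 3.7]{DHM}.

\subsection*{Results}

A Kleinian group has a closed quasi-Fuchsian subgroup exactly when one of its finitely generated subgroups does, and the property is unchanged by passing to a subgroup of finite index. By Selberg's lemma, it is therefore enough to consider finitely generated torsion-free groups. Let $\Gamma$ be such a group and let $M$ be an irreducible compact core of $\HH^3/\Gamma$.

To \emph{compress} a compact $3$--manifold will mean to cut it along disks until its boundary is incompressible, and then to discard all components with abelian fundamental group. Each remaining component $X$ has a characteristic submanifold $V(X)$, which consists of $I$--bundles, solid tori and thickened tori, and which encloses the essential annuli of $X$ (see Section~\ref{sec:jsj}). Compress $M$, and then repeat the following move for as long as possible:
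\begin{quote}
If $X$ is one of the current components and $V$ is a component of $V(X)$ whose fundamental group contains a parabolic element of $\Gamma$, delete $V$ from $X$ and compress what is left.
\end{quote}
This process stops (Lemma~\ref{lem:stops}). We call the outcome, which may be empty, a \emph{reduced core} for $\Gamma$. The results below hold whatever choices are made along the way. A component of a reduced core is a \emph{degenerate $I$--bundle} if it is an $I$--bundle over a closed surface and its fundamental group is a geometrically infinite subgroup of $\Gamma$.

\smallskip
Our first theorem answers Agol's question.

\begin{thm}[Topological criterion]\label{thm:core}
A finitely generated torsion-free Kleinian group contains a closed quasi-Fuchsian subgroup if and only if its reduced core has a component that is not a degenerate $I$--bundle.
\end{thm}

For example, suppose that $M$ is acylindrical, meaning that it has incompressible boundary and no essential annuli, and that $\pi_1(M)$ is nonabelian. Then every complete hyperbolic structure on the interior of $M$ contains a closed immersed quasi-Fuchsian surface, no matter which curves of $\partial M$ are parabolic. See Corollary~\ref{cor:acyl}.

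\smallskip
For geometrically finite groups, the answer can also be seen on the sphere at infinity. Here the conical limit set is the limit set with the parabolic fixed points removed \cite{BM}. A continuum is \emph{nondegenerate} if it has more than one point.

\begin{thm}[Limit set criterion]\label{thm:limit}
For a geometrically finite Kleinian group $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ contains a closed quasi-Fuchsian subgroup;
\item the conical limit set of $\Gamma$ contains a Jordan curve;
\item the conical limit set of $\Gamma$ contains a nondegenerate continuum;
\item a torsion-free finite index subgroup of $\Gamma$ has nonempty reduced core.
\end{enumerate}
\end{thm}

The surfaces in both theorems are supplied by a purely topological statement. Let $X$ be a compact orientable hyperbolizable $3$--manifold with incompressible boundary and nonabelian fundamental group. Let $\mc P$ be a collection of disjoint, essential, pairwise nonparallel simple closed curves on the non-toral components of $\partial X$. A nontrivial element of $\pi_1(X)$ is \emph{forbidden} if it is conjugate to a power of a curve of $\mc P$ or into the group of a boundary torus. A subgroup is \emph{clean} if it has no forbidden elements.

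\begin{thm}[Avoiding curves]\label{thm:avoid}
With $X$ and $\mc P$ as above, suppose that no forbidden element is represented by the core of a (possibly singular) essential annulus in $X$. Then $\pi_1(X)$ contains a clean closed surface subgroup of genus at least two.
\end{thm}

\subsection{Relation to earlier work}
The closest earlier work is Kerber's thesis \cite{Ker}, which takes up the infinite covolume problem, outlines a strategy for it, and settles it for books of $I$--bundles. Theorem~\ref{thm:core} extends that characterization to arbitrary cores. Cooper--Long--Reid \cite{CLR} constructed closed essential surfaces in manifolds with incompressible boundary, but their surfaces can have accidental parabolics.

We borrow the overall plan of Masters--Zhang and Baker--Cooper \cite{MZ1,BC15}: assemble a convex manifold from pieces, and take a surface in its boundary. Their pieces include rank two cusps, whereas ours include finite covers of the closed surfaces in $\partial X$. Two new difficulties result. Lifts of these surfaces overlap along the characteristic submanifold, and every lift of every curve of $\mc P$ to the covers must be dealt with. The second is handled by Proposition~\ref{prop:cover}, an analogue for curves on a closed surface of the conservative separability theorem of \cite{MZ1,BC13}. Our combination argument is in the spirit of Gitik \cite{Git} and Baker--Cooper \cite{BC08}. We also rely on the Cooper--Futer theorem on cusped surfaces with a prescribed slope \cite{CF}.

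\subsection{Strategy of proof and outline}
Necessity is the easier direction. In Section~\ref{sec:reduced} we show that a continuum of conical limit points survives each move in the construction of the reduced core.

Theorem~\ref{thm:avoid} is proved in three steps, using a criterion for combining subgroups that we establish in Section~\ref{sec:chains}. First, in Section~\ref{sec:shields}, we build a \emph{shield} for each curve of $\mc P$. This is a clean subgroup together with a family of components of $\partial\wt X$, which jointly separate the two endpoints of a lift of the curve. Second, in Section~\ref{sec:covers}, we construct covers of the components of $\partial X$ that leave room to attach the shields far apart, and in which each curve of $\mc P$ has connected preimage. A single shield then protects all lifts of its curve. Third, in Section~\ref{sec:assembly}, we glue the shields to these covers. The resulting manifold has a new boundary component, and the shields keep all forbidden elements out of it. The main theorems are deduced in the same section, and Section~\ref{sec:examples} contains examples.

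\section{Background}
From now on, Kleinian groups are torsion-free unless stated otherwise. We write $\Lambda(A)$, $\Omega(A)$ and $\CH(A)$ for the limit set of $A$, its domain of discontinuity, and the convex hull of its limit set. The closed $t$--neighborhood of a set is denoted $N_t(\cdot)$.

\subsection{Kleinian groups and their cores}\label{sec:cores}
Let $\Gamma$ be finitely generated and nonelementary, and let $M$ be an irreducible compact core of $\HH^3/\Gamma$. By the relative core theorem \cite{McC} and the uniqueness of cores \cite{MMS}, $M$ has a \emph{parabolic locus} $P\subset\partial M$. It consists of the boundary tori and of disjoint, nonparallel, incompressible annuli, and a nontrivial element of $\Gamma$ is parabolic exactly when it is conjugate into the group of a component of $P$. The group $\Gamma$ is a lattice exactly when every component of $\partial M$ is a torus. Any compact, connected, irreducible, $\pi_1$--injective submanifold $X\subset M$ with nonabelian group lifts to a core of $\HH^3/\pi_1(X)$, and so has a parabolic locus of its own.

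We use two cases of Thurston's hyperbolization theorem for pared manifolds \cite{Mor}. There is a geometrically finite group $\Gamma'$ and an isomorphism $\Gamma\to\Gamma'$ under which the parabolic elements correspond exactly. Also, there is a geometrically finite group $G$ for which $(\HH^3\cup\Omega(G))/G$ is $M$ with its boundary tori removed.

The next statement is a standard consequence of tameness \cite{Ag,CG} and Canary's covering theorem \cite{Can}.

\begin{theorem}[Covering theorem]\label{th:covering}
Suppose that $\Gamma$ has infinite covolume and that $H<\Gamma$ is finitely generated and geometrically infinite. Then $\Gamma$ is geometrically infinite, and a conjugate of $H$ contains a finite index subgroup of the image of $\pi_1(Q)$, for some component $Q$ of $\partial M\ssm P$.
\end{theorem}

\subsection{The characteristic submanifold}\label{sec:jsj}
Let $X$ be compact, orientable and hyperbolizable, with incompressible boundary and nonabelian group. A $\pi_1$--injective map of an annulus $(A,\partial A)\to(X,\partial X)$ is \emph{essential} if it is not homotopic into $\partial X$ as a map of pairs, or equivalently if its lifts to $\wt X$ join distinct components of $\partial\wt X$. So a nontrivial element is the core of an essential annulus exactly when it stabilizes two distinct components of $\partial\wt X$.

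By Jaco--Shalen \cite{JS} and Johannson \cite{Joh}, together with hyperbolization, there is a submanifold $V(X)$ with the following properties; see also \cite{Mor,CM}.
\begin{enumerate}
\item Each component is a solid torus, a thickened torus, or an $I$--bundle over a surface of negative Euler characteristic that meets $\partial X$ in its $\partial I$--bundle. The frontier of $V(X)$ consists of essential annuli.
\item Every essential annulus is homotopic into $V(X)$ as a map of pairs.
\item Each component $W$ of the closure of $X\ssm V(X)$ is either a product region between two frontier annuli or an \emph{acylindrical piece}. In the latter case, $W$ minus its frontier annuli and the tori of $\partial X$ has a finite volume hyperbolic metric with totally geodesic boundary.
\end{enumerate}
In our convention, a collar of a boundary torus that meets no essential annulus is not part of $V(X)$.

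A frontier annulus lifts to \emph{strips} in $\wt X$. Each strip separates $\wt X$, and its two boundary lines lie in different components of $\partial\wt X$. Thus a simple closed curve of $\partial X$ in minimal position with the frontier has lifts that cross each strip at most once. If such a curve meets a union of frontier annuli, it acts hyperbolically on the tree dual to those annuli.

\subsection{Overlaps of convex hulls}
The following lemma is standard.

\begin{lemma}\label{lem:overlap}
Let $A,A'$ be nontrivial convex cocompact subgroups of a Kleinian group $G$, and let $t>0$.
\begin{enumerate}
\item $A\cap A'$ acts cocompactly on $N_t(\CH(A))\cap N_t(\CH(A'))$. Hence $A\cap A'$ is convex cocompact, and $\Lambda(A\cap A')=\Lambda(A)\cap\Lambda(A')$.
\item The set $N_t(\CH(A))\cap gN_t(\CH(A'))$ is nonempty for only finitely many double cosets $AgA'$. Hence its diameter is bounded, independently of $g$, when $A\cap gA'g^{-1}$ is trivial.
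\end{enumerate}
\end{lemma}

\begin{proof}
Write the two neighborhoods as $AK$ and $A'K'$ with $K,K'$ compact. The set $J=\{g\in G: K\cap gK'\ne\emptyset\}$ is finite, which gives (2). A point of $AK\cap A'K'$ lies in some $aK\cap a'K'$ with $a^{-1}a'\in J$. Two pairs $(a,a')$ with the same value of $a^{-1}a'$ differ by left multiplication by an element of $A\cap A'$, which gives (1).
\end{proof}

We will also use the fact that if $C\subset\HH^3$ is closed and convex, $x\in\HH^3$, and $y\in C$, then $[x,y]$ passes within distance $1$ of the point of $C$ nearest to $x$.

\subsection{Surfaces in finite volume manifolds}
We need the following part of \cite[Theorems 1.1 and 1.2]{CF}.

\begin{theorem}[Cooper--Futer]\label{th:CF}
Let $D$ be a compact orientable $3$--manifold whose interior is hyperbolic of finite volume. Then $\pi_1(D)$ has a closed quasi-Fuchsian subgroup. Moreover, for every slope $\mu$ on a component of $\partial D$, there is a compact connected surface $S$ with $\partial S\neq\emptyset$ and $\chi(S)<0$, and a $\pi_1$--injective map $(S,\partial S)\to(D,\partial D)$, such that every component of $\partial S$ covers $\mu$ and only peripheral elements of $\pi_1(S)$ map to parabolics.
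\end{theorem}

\section{Reduced cores and continua}\label{sec:reduced}

We first check that reduced cores exist. The argument is the usual one for the finiteness of hierarchies \cite[Chapter IV]{Jaco}.

\begin{lemma}\label{lem:stops}
The construction of a reduced core stops after finitely many moves.
\end{lemma}

\begin{proof}
Each move replaces a component by finitely many others. If the process did not stop, there would be an infinite sequence $X_0\supset X_1\supset\cdots$ in which $X_{i+1}$ results from applying a move to $X_i$. After a small isotopy, $X_{i+1}$ lies in the interior of $X_i$ and misses an essential annulus $A_i$ of $X_i$, taken from the frontier of the deleted component. The surfaces $\partial X_i$ are disjoint and incompressible in $X_0$. By Haken's finiteness theorem, all but boundedly many of the regions between them are products.

The region containing $A_i$ meets both $\partial X_i$ and $\partial X_{i+1}$, since $X_i$ is connected. If it were a product, it would be a collar of a component of $\partial X_i$, and $A_i$ would be inessential. So there are infinitely many nonproduct regions, a contradiction.
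\end{proof}

The goal of this section is the following.

\begin{proposition}[Continua survive]\label{prop:descent}
Let $\Gamma$ be finitely generated and nonelementary, and let $\Gamma'$ be geometrically finite with the same parabolics, as in Section~\ref{sec:cores}. Let $C\subset\Lambda(\Gamma')$ be a nondegenerate continuum containing no parabolic fixed point. Then there is a component $X$ of the reduced core for $\Gamma$ such that $C$ lies in the limit set of a conjugate of $\pi_1(X)$, viewed as a subgroup of $\Gamma'$.
\end{proposition}

We begin with a single splitting. Parabolic elements need not fix a point of the tree in the next lemma.

\begin{lemma}\label{lem:tree}
Let a geometrically finite group $A$ act cocompactly and without inversions on a simplicial tree $T$, with trivial or parabolic edge stabilizers. If $C\subset\Lambda(A)$ is a nondegenerate continuum containing no parabolic fixed point, then $C\subset\Lambda(A_v)$ for some vertex stabilizer $A_v$.
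\end{lemma}

\begin{proof}
Choose an invariant family of disjoint horoballs at the parabolic fixed points, small enough that each bounding horosphere meets $\CH(A)$ in a connected set. Removing their interiors from $\CH(A)$ leaves a set $\mc H$ on which $A$ acts cocompactly. Fix a continuous equivariant map $f\colon\mc H\to T$.

Let $s\subset T$ be either the midpoint of an edge or the union of the closed half-edges at a vertex. The stabilizer $A_s$ acts cocompactly on $f^{-1}(s)$. Let $Z(s)$ be the union of $f^{-1}(s)$ with the horoballs that meet it. In the ball model, only finitely many horoballs have diameter exceeding a given positive number. So $Z(s)$ accumulates on $S^2$ only at $\Lambda(A_s)$ and at parabolic fixed points.

Each $\xi\in C\ssm\Lambda(A_s)$ therefore has a half-space neighborhood $U$ disjoint from $Z(s)$. Any two points of $U\cap\mc H$ can be joined in $\mc H\ssm f^{-1}(s)$, by following the geodesic between them and detouring along horospheres. Hence $f(U\cap\mc H)$ lies in one component of $T\ssm s$, which we call the \emph{side} of $\xi$. It is a locally constant function of $\xi$.

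When $s$ is a midpoint, $C$ misses $\Lambda(A_s)$, so all points of $C$ have the same side. Orient the edge toward that side. If $C\not\subset\Lambda(A_v)$, then taking $s$ to be the half-edges at $v$ shows that some edge points away from $v$. So if the lemma fails, there is an infinite directed ray in $T$. Let $s_1,s_2,\dots$ be the midpoints of its edges.

The sets $f^{-1}(s_n)$ leave every compact set, and each lies in a uniform neighborhood of a point or of one of the horoballs. After passing to a subsequence, they converge to a single point $\zeta\in S^2$. Pick $\xi\in C\ssm\{\zeta\}$. Only finitely many horoballs come close to both $\zeta$ and $\xi$, and none is based at $\xi$. So one half-space neighborhood $U$ of $\xi$ misses $Z(s_n)$ for all large $n$. For a fixed $x\in U\cap\mc H$, the point $f(x)$ then lies beyond infinitely many of the $s_n$, which is impossible.
\end{proof}

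\begin{proof}[Proof of Proposition~\ref{prop:descent}]
If $\Gamma$ is a lattice, the reduced core is $M$ and there is nothing to prove. Otherwise, all finitely generated subgroups of $\Gamma'$ are geometrically finite by Theorem~\ref{th:covering}. Say that a $\pi_1$--injective submanifold \emph{carries} $C$ if $C$ lies in the limit set of a conjugate of the group of one of its components. By Lemma~\ref{lem:tree}, this property persists under cutting along disks and under cutting along incompressible annuli with parabolic core. An abelian group has at most two limit points, so the property also persists under compression.

It remains to show that if $X$ carries $C$ and a move deletes $V$, then $X\ssm V$ carries $C$. If $V$ is a solid or thickened torus, its frontier annuli have parabolic cores, and we simply cut along them.

Suppose that $V$ is an $I$--bundle over $Y$. If $Y$ is nonorientable, its orientation character vanishes on $\partial Y$, and so extends to a homomorphism $\pi_1(X)\to\Z/2$ that vanishes on each component of $X\ssm V$. These components lift to the corresponding double cover, and the limit set is unchanged. We may therefore assume that $V=Y\times I$.

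We claim that some homotopically nontrivial simple closed curve $c\subset Y$ is parabolic. Let $p\in\pi_1(V)$ be parabolic, and let $P_0$ be the corresponding component of the parabolic locus of $X$. Since $p$ fixes a vertex of the tree dual to the frontier of $V$, we can isotope $P_0$ off that frontier (Section~\ref{sec:jsj}). If $P_0\subset Y\times\partial I$, take $c$ to be its core. Otherwise $p$ fixes a second vertex of the tree, and hence an edge at the vertex of $V$. A component of $\partial Y$ is then parabolic, and we take $c$ parallel to it.

Cut $Y$ along $c$, and then along arcs with endpoints on the copies of $c$, until only disks and collars of $\partial Y$ remain. The corresponding cuts of $X$ are along the parabolic annulus $c\times I$ and along disks. They leave balls and a copy of $X\ssm V$, which must therefore carry $C$.
\end{proof}

\section{Geometric arguments: chains of convex hulls}\label{sec:chains}

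We now begin the proof of Theorem~\ref{thm:avoid}. Fix $X$ and $\mc P$ as in its statement. The hypothesis says that
\begin{equation}\label{eq:one}
\text{each forbidden element stabilizes exactly one component of }\partial\wt X.
\end{equation}
If every component of $\partial X$ is a torus, Theorem~\ref{th:CF} provides the surface. If some non-toral component of $\partial X$ contains no curve of $\mc P$, its group is clean by \eqref{eq:one}. We assume that neither happens.

We are also free to replace $X$ by a finite cover and $\mc P$ by its preimage. By residual finiteness, there is a regular cover in which every component of the preimage of $\mc P$ has degree at least $4$. A component $Q$ of $\partial X\ssm\mc P$ with $\chi(Q)<0$ has at most $3|\chi(Q)|$ ends. A component of its preimage, of degree $d$ and genus $g$, thus has $2g-2\ge d|\chi(Q)|/4>0$.

\begin{convention}\label{conv}
Until Theorem~\ref{thm:avoid} is proved, $\mc P$ is nonempty and meets every non-toral component $F$ of $\partial X$, and every component of $F\ssm\mc P$ has genus at least two. We identify $X$ minus its boundary tori with $(\HH^3\cup\Omega(G))/G$, for a geometrically finite group $G$.
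\end{convention}

All parabolics of $G$ are forbidden, so finitely generated clean subgroups of $G$ are convex cocompact by Theorem~\ref{th:covering}. We call the components of $\Omega(G)$ \emph{planes}. By \eqref{eq:one}, the stabilizer $G_B$ of a plane $B$ has no parabolics, so it is a closed quasi-Fuchsian group. Its limit set $\Lambda_B$ is the frontier of $B$. Since $G_B$ contains forbidden elements, it stabilizes no other plane. The hulls $\CH(G_B)$ form a locally finite family, so only finitely many $\Lambda_B$ have diameter exceeding a given positive number.

\smallskip
A \emph{configuration} is a triple $\mf c=(\Pi,\mc A,K)$ in which
\begin{itemize}
\item $\Pi<G$ is nontrivial and convex cocompact;
\item $\mc A$ is a union of finitely many $\Pi$--conjugacy classes of nontrivial convex cocompact subgroups of $G$, called the \emph{members} of $\mf c$, such that $\Lambda(A)\cap\Lambda(A')\subset\Lambda(\Pi)$ for all distinct $A,A'\in\mc A$;
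\item $K=N_t(\CH(\Pi))$, with $t$ large enough that $K$ meets the hull of every member.
\end{itemize}
The \emph{footprint} of $\mf c$ on a member $A$ is the convex set $K\cap\CH(A)$. It is cocompact under $\Pi\cap A$ by Lemma~\ref{lem:overlap}. The group $G$ acts on configurations in the obvious way.

\begin{lemma}\label{lem:projection}
For each configuration there is an $r$ such that, for distinct members $A,A'$, the nearest point projection of $\CH(A')$ to $\CH(A)$ lies within distance $r$ of the footprint on $A$.
\end{lemma}

\begin{proof}
Let $C$ be the footprint on $A$. The set $U=K\cup\CH(A')$ is a union of two convex sets that meet. So it is connected, and a geodesic from a point of $U$ to a point of $C$ stays in $N_1(U)$. The projection of $U$ to $\CH(A)$ is therefore a connected set that contains $C$ and lies in
\[
\big(N_2(K)\cap\CH(A)\big)\ \cup\ \big(N_2(\CH(A'))\cap\CH(A)\big).
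\]
We apply Lemma~\ref{lem:overlap}, whose bounds are uniform because there are finitely many conjugacy classes of members. The first set lies within bounded distance of $C$. If $A\cap A'$ is nontrivial, the second lies within bounded distance of $\CH(A\cap A')$, which is contained in $C$ by the definition of a configuration. If $A\cap A'$ is trivial, the second set has bounded diameter, and connectedness completes the proof.
\end{proof}

Fix finitely many configurations. An \emph{$R$--chain} is a bi-infinite sequence
\[
\dots,\ \mf c_0,\ A_0,\ \mf c_1,\ A_1,\ \mf c_2,\ \dots
\]
in which each $\mf c_i$ is a $G$--translate of one of the fixed configurations, $A_i$ is a member of both $\mf c_i$ and $\mf c_{i+1}$, their footprints on $A_i$ are at distance at least $R$, and $A_i\ne A_{i+1}$. An element $g\in G$ \emph{shifts} the chain if, for some $k>0$, it takes each $\mf c_i$ to $\mf c_{i+k}$ and each $A_i$ to $A_{i+k}$.

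\begin{proposition}[Chains]\label{prop:chain}
For all sufficiently large $R$, every $g\in G$ that shifts an $R$--chain is loxodromic. If $g$ is also forbidden, then every $A_i$ contains a nontrivial power of $g$.
\end{proposition}

\begin{proof}
Take $r$ from Lemma~\ref{lem:projection}, valid for all the fixed configurations. Let $[x_i,y_i]\subset\CH(A_i)$ be the shortest segment from the footprint of $\mf c_i$ to that of $\mf c_{i+1}$, and let $p_i$ be its midpoint.

The projection $q$ of $p_{i+1}$ to $\CH(A_i)$ is within $r$ of a point $q'$ of the footprint of $\mf c_{i+1}$. The segment $[p_i,p_{i+1}]$ passes within $1$ of $q$, and $[p_i,q']$ passes within $1$ of $y_i$. Hence $[p_i,p_{i+1}]$ passes within $r+2$ of $y_i$. In the same way, $[p_i,p_{i-1}]$ passes within $r+2$ of $x_i$.

As $R\to\infty$, the piecewise geodesic through the $p_i$ thus has side lengths tending uniformly to infinity and angles tending uniformly to $\pi$. For large $R$ it is a quasigeodesic with universal constants. Since $g$ translates it, $g$ is loxodromic. Moreover, every $[x_i,y_i]$ lies within distance $t$ of the axis of $g$, for a constant $t$ independent of $R$.

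If $g$ is forbidden, it lies in a conjugate $Z$ of one of the finitely many cyclic groups generated by curves of $\mc P$. The set $N_t(\CH(Z))\cap\CH(A_i)$ has diameter at least $R$. For large $R$, Lemma~\ref{lem:overlap}(2) gives $Z\cap A_i\neq1$.
\end{proof}

\section{Pages and shields}\label{sec:shields}

A lift $\ell$ of a curve $\gamma\in\mc P$ is a line in a plane. Its two \emph{endpoints} are the fixed points of the loxodromic element that translates it. A \emph{shield} for $\gamma$ is a triple $(\Pi,\mc B,\ell)$, where $\Pi<G$ is nontrivial, finitely generated and clean, $\mc B$ is a union of finitely many $\Pi$--orbits of planes, and $\ell$ is a lift of $\gamma$ in a plane of $\mc B$, such that
\begin{enumerate}
\item[(S1)] $\Lambda_B\cap\Lambda_{B'}\subset\Lambda(\Pi)$ for all distinct $B,B'\in\mc B$;
\item[(S2)] every path in $S^2$ joining the endpoints of $\ell$ meets $\Lambda(\Pi)$ or a plane of $\mc B$.
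\end{enumerate}
By (S1), a shield gives a configuration whose members are the groups $G_B$ with $B\in\mc B$.

\begin{proposition}\label{prop:shield}
Every curve of $\mc P$ has a shield.
\end{proposition}

\subsection{Pages}
Property (S2) will come from a surface with boundary. A \emph{page} for $\gamma$ is a $\pi_1$--injective map $(\Sigma,\partial\Sigma)\to(X,\partial X)$ of a compact connected surface, together with a lift $\wt\Sigma\to\wt X$ and a lift $\ell$ of $\gamma$, such that the image $\Pi_0<G$ of $\pi_1(\Sigma)$ is clean and $\partial\wt\Sigma$ meets $\ell$ exactly once, transversely.

A page is not a disk, because $\ell$ separates its plane. Its boundary curves are therefore nontrivial, and they avoid the tori of $\partial X$ because $\Pi_0$ is clean. So we may assume that $\wt\Sigma$ maps into $\HH^3\cup\Omega(G)$. Let $\mc B_0$ be the set of planes that contain the image of a line of $\partial\wt\Sigma$. This is a union of finitely many $\Pi_0$--orbits, and $\Pi_0\cap G_B\ne1$ for every $B\in\mc B_0$.

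\begin{lemma}[Pages separate]\label{lem:separate}
Every path in $S^2$ joining the endpoints of $\ell$ meets $\Lambda(\Pi_0)$ or a plane of $\mc B_0$.
\end{lemma}

\begin{proof}
Otherwise the path and $\ell$ form a loop in $\Omega(\Pi_0)$ that crosses $\partial\wt\Sigma$ exactly once. But $\wt\Sigma$ maps properly to the simply connected manifold $\HH^3\cup\Omega(\Pi_0)$, taking boundary to boundary. Its mod $2$ intersection number with every loop is therefore zero.
\end{proof}

Put $\mc P$ in minimal position with the frontier of $V(X)$. By \eqref{eq:one}, no frontier annulus meets a boundary torus and $V(X)$ has no thickened torus component. Every element in the group of a component of $V(X)$ then has a power stabilizing two planes. So each curve of $\mc P$ either crosses a frontier annulus, or lies in an acylindrical piece and is not parallel to the frontier.

\begin{lemma}[Acylindrical pages]\label{lem:page}
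If $\gamma$ lies in an acylindrical piece $W$, then it has a page such that
\begin{enumerate}
\item no nontrivial element of $\Pi_0$ stabilizes two planes of $\mc B_0$, and
\item no nontrivial element of $G$ stabilizes three planes of $\mc B_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be obtained from $W\cap\partial X$ by removing the tori, and open annular neighborhoods of the curves of $\mc P$ that lie in $W$. Let $D$ be the double of $W$ along $Q$. The curves just removed can be realized as disjoint geodesics in the totally geodesic boundary of $W$. The interior of $D$ is thus the complement of a geodesic link in a finite volume hyperbolic manifold, so it is hyperbolic of finite volume (see \cite{Koj}).

The annulus around $\gamma$ doubles to a torus $T_\gamma\subset\partial D$. Let $\mu\subset T_\gamma$ be the double of a spanning arc, so that $\mu$ meets $\gamma$ once. Let $S\to D$ be given by Theorem~\ref{th:CF} for this slope. Since $Q$ is incompressible, after a homotopy rel boundary the preimage of $Q$ consists of proper arcs and homotopically nontrivial circles. Cut $S$ along it, and let $\Sigma$ be a piece that maps to $W$ and contains an arc of $\partial S$. Then $(\Sigma,\partial\Sigma)\to(X,\partial X)$ is $\pi_1$--injective.

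Choose a lift $\wt\Sigma\to\wt W$, where we regard $\wt W$ as a subset of both $\wt X$ and $\wt D$. Let $\ell$ be a lift of $\gamma$ crossed by $\partial\wt\Sigma$, and let $\wt T_\gamma$ be the component of $\partial\wt D$ containing it. All crossings with $\ell$ occur along $\partial\wt S$. Only one line of $\partial\wt S$ maps to $\wt T_\gamma$, since the stabilizers of two such lines would generate a nonabelian group. That line maps homeomorphically to a lift of $\mu$. So there is exactly one crossing.

An element of $\Pi_0$ that is peripheral in $D$ is conjugate in $\pi_1(D)$ to a power of $\mu$. The folding retraction $D\to W$ kills $\mu$, so this element is trivial. To see that $\Pi_0$ is clean, it now suffices to check that each forbidden element $g$ stabilizing $\wt W$ is peripheral in $D$. Let $T$ be the tree dual to the frontier of $V(X)$, and let $v$ be the vertex of $\wt W$. The element $g$ stabilizes a lift of a boundary torus or of a curve of $\mc P$, and this lift crosses no strip because $g$ fixes $v$. If the lift were not in $\wt W$, then $g$ would fix an edge of $T$, and $g^2$ would contradict \eqref{eq:one}. So $g$ is peripheral in $D$, and $\Sigma$ is a page.

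Each plane $B$ projects to a subtree $T_B\subset T$. Since $B$ contains at most one boundary line of each strip, $B\cap\wt W$ is connected. For $B\in\mc B_0$, this set is one of the totally geodesic boundary components of $\wt W$. A nontrivial element of $\pi_1(W)$ that preserves two of these components is parabolic in the metric of $W$, and the two components are tangent at its fixed point. Such an element is peripheral in $D$, which gives (1). It cannot preserve a third component, since a convex set has at most two boundary planes tangent at a given point. Finally, an element of $G$ that stabilizes three planes $B,B',B''\in\mc B_0$ preserves $T_B\cap T_{B'}\cap T_{B''}$. This subtree is $\{v\}$, because each strip meets only two planes. The element thus lies in $\pi_1(W)$, which gives (2).
\end{proof}

\subsection{Absorbing the overlaps}
Distinct planes of $\mc B_0$ may have frontiers that meet outside $\Lambda(\Pi_0)$. To obtain (S1), we enlarge the group.

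\begin{proof}[Proof of Proposition~\ref{prop:shield}]
Suppose first that $\gamma$ crosses a frontier annulus. That annulus is a page for $\gamma$, and $\mc B_0$ consists of two planes $B,B'$. The group $\Pi=G_B\cap G_{B'}$ contains $\Pi_0$ and is clean by \eqref{eq:one}. Lemmas~\ref{lem:overlap} and~\ref{lem:separate} show that $(\Pi,\mc B_0,\ell)$ is a shield.

Otherwise, take the page from Lemma~\ref{lem:page}. Let $\mc O$ be the set of unordered pairs $O=\{B,B'\}$ of distinct planes of $\mc B_0$ for which $G_O=G_B\cap G_{B'}$ is nontrivial. Each $G_O$ is clean and convex cocompact, with limit set $\Lambda_O=\Lambda_B\cap\Lambda_{B'}$.

The group $\Pi_0$ acts freely on $\mc O$ by Lemma~\ref{lem:page}(1), and it has finitely many orbits. Indeed, the hulls of $\Pi_0$, $G_B$ and $G_{B'}$ meet pairwise, so by thinness of triangles some point of $\CH(\Pi_0)$ is within $1$ of the other two. Finiteness follows from the cocompactness of $\Pi_0$ and the local finiteness of the hulls.

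By Lemmas~\ref{lem:overlap} and~\ref{lem:page}, $\Lambda_O$ is a compact subset of $\Omega(\Pi_0)$ that misses $\Lambda_{B''}$ for all $B''\in\mc B_0\ssm O$. In particular, the sets $\Lambda_O$ are pairwise disjoint. A compact subset of $\Omega(\Pi_0)$ meets only finitely many $\Lambda_B$ with $B\in\mc B_0$, since each of these curves meets $\Lambda(\Pi_0)$ and their diameters tend to zero. We can therefore choose, $\Pi_0$--equivariantly, pairwise disjoint open sets $U_O\supset\Lambda_O$ such that
\begin{equation}\label{eq:U}
U_O\cap\Lambda_B=\emptyset\qquad\text{for all }B\in\mc B_0\ssm O.
\end{equation}

The group $\Pi_0$ and the groups $G_O$ form a configuration $\mf c$. Fix $R$ from Proposition~\ref{prop:chain} for it. The footprint on $G_O$ is compact, and $S^2\ssm U_O$ is a compact subset of $\Omega(G_O)$. By residual finiteness, we can choose finite index subgroups $G'_O<G_O$, equivariantly, so that each nontrivial element of $G'_O$ moves the footprint to distance at least $R$ from itself and maps $S^2\ssm U_O$ into $U_O$. Set
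\[
\Pi=\langle \Pi_0,\ G'_O : O\in\mc O\rangle,\qquad \mc B=\Pi\cdot\mc B_0.
\]
Then $\Pi$ is finitely generated, and (S2) holds by Lemma~\ref{lem:separate}.

\smallskip
\emph{The group $\Pi$ is clean.} It is the image of the free product of $\Pi_0$ with one $G'_O$ from each orbit. View this free product as a star-shaped graph of groups centered at $\Pi_0$, and label the vertices of its Bass--Serre tree equivariantly by translates of $\mf c$ and conjugates of the $G_O$. The labels along any line form an $R$--chain, by the choice of $G'_O$ and the freeness of the action on $\mc O$. Since the $G_O$ are clean, Proposition~\ref{prop:chain} shows that an element acting hyperbolically on the tree does not have forbidden image. Every other element is conjugate into a factor, and the factors are clean.

\smallskip
\emph{Property (S1) holds.} Every plane $B\in\mc B$ can be written as
\[
B=g_1\cdots g_mB_0,\qquad B_0\in\mc B_0,\quad g_j\in G'_{O_j},\quad O_j\in\mc O.
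\]
Let $m(B)$ be the least possible $m$. In a shortest expression with $m\geq 1$, we have $g_j\ne1$, $O_j\ne O_{j+1}$ and $B_0\notin O_m$. Applying \eqref{eq:U} and then the $g_j$ from right to left gives $\Lambda_B\subset U_{O_1}$.

Suppose that $B,B'\in\mc B$ are distinct and that $\Lambda_B$ meets $\Lambda_{B'}$. Translate the pair by $\Pi$ so that $B'\in\mc B_0$ and, subject to this, $m(B)$ is as small as possible. If $m(B)\ge1$, then $\Lambda_{B'}$ meets $U_{O_1}$, so $B'\in O_1$ by \eqref{eq:U}. Then $g_1^{-1}$ fixes $B'$ and decreases $m(B)$, a contradiction. So both planes are in $\mc B_0$ and form a pair $O\in\mc O$. Hence $\Lambda_B\cap\Lambda_{B'}=\Lambda(G'_O)\subset\Lambda(\Pi)$.
\end{proof}

\section{Covers with connected preimages}\label{sec:covers}

This section concerns only surfaces.

\begin{proposition}\label{prop:cover}
Let $F$ be a closed connected orientable surface, and let $\mc P\subset F$ be a nonempty multicurve whose complementary components all have genus at least two. Let $F^\infty\to F$ be a covering with finitely many components, each with finitely generated fundamental group, in which the preimage of $\mc P$ has no compact component. Let $K\subset F^\infty$ be compact.

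Then for every sufficiently large odd $n$, there is a connected cover $\wh F\to F$ of degree $n$ in which each curve of $\mc P$ has connected preimage, and such that $K\to F$ lifts to an embedding $K\to\wh F$.
\end{proposition}

The proof completes immersions of finite graphs to coverings, as in Stallings \cite{Sta}. It ends with Ore's theorem that every even permutation of a finite set is a commutator of two permutations \cite{Ore}.

\begin{proof}
Choose a one-holed torus in each component $Q$ of $F\ssm\mc P$, and let $\Delta_Q$ be a spine for it with one vertex. The complement $Y$ of these tori is connected, and every component of $Y\ssm\mc P$ meets $\partial Y$. So $Y$ has a spine $\Delta_Y$ that contains $\mc P$ and has no vertex of valence one. Let $\Delta$ be the disjoint union of all these spines.

The surface $F$ is obtained from $\Delta$ by attaching annuli $A_Q$ along immersed loops $\sigma_Q$ in $\Delta_Q$ and $\tau_Q$ in $\Delta_Y$. The loop $\tau_Q$ traverses an edge outside $\mc P$, since $Q$ has genus at least two. Fix a spanning arc of each $A_Q$ that joins two vertices.

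For a finite graph $\Theta$ immersed in $\Delta$, an \emph{elevation} of an attaching loop is a circle component of its fiber product with $\Theta$. A \emph{partial cover} is such a graph together with finitely many annuli, each finitely covering some $A_Q$ and attached along elevations of $\sigma_Q$ and $\tau_Q$, with no elevation used twice. If $\Theta\to\Delta$ is a covering and every elevation is used, the result is a cover of $F$. A partial cover is \emph{open} if the preimage of $\mc P$ in $\Theta$ contains no circle.

\smallskip
\emph{Step 1: $K$ embeds in an open partial cover.} The space $F^\infty$ is a graph $\Delta^\infty$ with annuli and infinite strips attached. Each component of $\Delta^\infty$ has finitely generated group, since this group is an intersection of two finitely generated subgroups of $\pi_1(F)$. Keep the annuli that meet $K$. In each strip that meets $K$, keep a long rectangle whose short sides are lifts of the spanning arc.

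Let $\Theta_0\subset\Delta^\infty$ be a finite subgraph containing $K\cap\Delta^\infty$ and the attaching loops of the kept annuli. Enlarge it to meet every component of $\Delta^\infty$ to which one of the strips meeting $K$ is attached, and so that it is a deformation retract of the union of the components that it meets. Each of these strips has four boundary rays, which eventually leave $\Theta_0$ and run out along trees. All these rays are eventually disjoint. Otherwise two of them would eventually coincide, whereas in the universal cover of a compact surface of negative Euler characteristic, distinct ends of boundary lines are distinct ends of the surface.

Let $\Theta_1$ be the union of $\Theta_0$ with the long sides of the rectangles. If the rectangles are long enough, then $K$ is contained in the resulting complex and misses their short sides. Their corners are then distinct vertices of valence one in $\Theta_1$, and each corner ends an unbranched path that reads a full period of the attaching loop.

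Glue together the two short sides of each rectangle. The quotient $\Theta$ of $\Theta_1$ still immerses in $\Delta$, because the attaching loops are immersed. The rectangles become annuli attached along distinct elevations, and $K$ remains embedded. Any new circle in $\Theta$ over $\Delta_Y$ reads a full period of some $\tau_Q$, so it does not lie over $\mc P$. Hence the partial cover is open.

\smallskip
\emph{Step 2: completion over the tori.} For each $Q$, extend the part of $\Theta$ over $\Delta_Q$ to a finite cover $\Theta_Q$ of $\Delta_Q$. Attach an annulus to each unused elevation of $\sigma_Q$. Attach its other end to a new circle component of $\Theta$, which reads the appropriate power of $\tau_Q$. The partial cover is still open.

\smallskip
\emph{Step 3: completion over $Y$.} The preimage of each curve $\gamma$ of $\mc P$ is a union of arcs and isolated vertices. For any large $n$, we can join these by paths of new edges, with new interior vertices, to form a single circle covering $\gamma$ with degree $n$. Add vertices until every vertex of $\Delta_Y$ has $n$ preimages. Over each edge outside $\mc P$, the existing edges define a partial bijection between two fibers; extend it to a bijection. This gives a cover $\Theta_Y\to\Delta_Y$ of degree $n$.

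\smallskip
\emph{Step 4: capping off.} Take $n$ odd, so that each curve of $\mc P$ has even monodromy in $\Theta_Y$. The loop $\tau_Q$ is homologous in $Y$ to a sum of curves of $\mc P$, so its monodromy is even too. The cycles of this permutation are the elevations of $\tau_Q$. The used cycles have the same lengths as the cycles of the monodromy of $\sigma_Q$ in $\Theta_Q$, which is a commutator. So the unused cycles also form an even permutation. Writing it as a commutator gives a further cover of $\Delta_Q$, whose elevations of $\sigma_Q$ match the unused elevations of $\tau_Q$ in number and degree. Add this cover and join matching elevations by annuli.

All elevations are now used, so we have a cover $\wh F\to F$ of degree $n$ containing $K$. It is connected because the preimage of a curve of $\mc P$ is connected.
\end{proof}

\section{Assembly: proofs of the main theorems}\label{sec:assembly}

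\subsection{Clean surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
We keep Convention~\ref{conv}. For each $\gamma\in\mc P$, take a shield $(\Pi_\gamma,\mc B_\gamma,\ell_\gamma)$ from Proposition~\ref{prop:shield}, and let $\mf c_\gamma$ be an associated configuration. Fix $R$ from Proposition~\ref{prop:chain} for these configurations.

Form a bipartite graph with a black vertex for each $\gamma\in\mc P$ and a white vertex for each non-toral component $F$ of $\partial X$. For each $\Pi_\gamma$--orbit of planes of $\mc B_\gamma$ lying over $F$, there is an edge $e$ from $\gamma$ to $F$. Choose a plane $B_e$ in that orbit, taking the plane that contains $\ell_\gamma$ to represent its own orbit. Fix a plane $B_F$ over each $F$, and elements $u_e\in G$ with $u_eB_e=B_F$. Set
\[
E_e=u_e(\Pi_\gamma\cap G_{B_e})u_e^{-1}<G_{B_F},
\]
and let $C_e$ be the footprint of $u_e\mf c_\gamma$ on $G_{B_F}$. The group $E_e$ is finitely generated and clean, and it acts cocompactly on $C_e$.

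\smallskip
\emph{Choosing the covers.} Fix $F$. Let $\phi\colon B_F\to\CH(G_{B_F})$ be a continuous equivariant map. It is proper, and its image is $t$--dense for some $t$. For each edge $e$ at $F$, choose a closed connected $E_e$--invariant set $K_e\subset B_F$ that contains $\phi^{-1}(N_{R+t}(C_e))$ and has compact quotient. Apply Proposition~\ref{prop:cover} to
\[
\bigsqcup_e K_e/E_e\ \subset\ \bigsqcup_e B_F/E_e.
\]
We obtain a cover $\wh F=B_F/\wh G_F$ of odd degree $n$, which we may take as large as we like and the same for all $F$.

Since $K_e$ is connected, the embedding of $K_e/E_e$ in $\wh F$ is induced by an element of $G_{B_F}$. Multiply $u_e$ on the left by this element, and change $E_e$, $C_e$ and $K_e$ accordingly. If translates of two footprints come within distance $R$, then the corresponding translates of the sets $K_e$ meet. So we now have:
\begin{enumerate}
\item[(a)] $E_e<\wh G_F$ for every edge $e$ at $F$;
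\item[(b)] the sets $hC_e$, indexed by the edges $e$ at $F$ and the cosets $hE_e\in\wh G_F/E_e$, are pairwise at distance at least $R$;
\item[(c)] for each curve of $\mc P$ on $F$, the group $\wh G_F$ is transitive on its lifts to $B_F$.
\end{enumerate}

\smallskip
\emph{The combined group.} Give the vertices the groups $\Pi_\gamma$ and $\wh G_F$. Give the edge $e$ the group $\Pi_\gamma\cap G_{B_e}$, mapped to $\Pi_\gamma$ by inclusion and to $\wh G_F$ by conjugation by $u_e$. Let $H$ be the fundamental group of one component of this graph of groups. The inclusions of the vertex groups and the elements $u_e$ define a homomorphism $\rho\colon H\to G$. They also define a $\rho$--equivariant labeling of the Bass--Serre tree, with black vertices labeled by translates of shields and white vertices by planes.

The neighbors of a black vertex are labeled bijectively by the planes of its shield. At a white vertex, the footprints of the neighbors are pairwise at distance at least $R$, by (b). So the labels along any line give an $R$--chain. By Proposition~\ref{prop:chain}, if $h\in H$ acts hyperbolically on the tree, then $\rho(h)$ is loxodromic. It is not forbidden, since otherwise a power of it would stabilize two planes, contrary to \eqref{eq:one}.

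All other elements of $H$ are conjugate into vertex groups. Thus $\rho$ is injective, and we regard $H$ as a subgroup of $G$. It is finitely generated and has no parabolics, so it is convex cocompact. Every forbidden element of $H$ fixes a white vertex.

\smallskip
\emph{A new boundary component.} Let $X_H=(\HH^3\cup\Omega(H))/H$, a compact irreducible manifold. Each plane that labels a white vertex has its frontier in $\Lambda(H)$, so it is a component of $\Omega(H)$. We claim that $\Omega(H)$ has some other component.

Let $\chi_0<0$ be the sum of $\chi(F)$ over the white vertices of our graph of groups. Then $\chi(H)=n\chi_0+\kappa$, where $\kappa$ is the contribution of the black vertices and the edges, which is independent of $n$. Hence
\[
\chi(\partial X_H)=2n\chi_0+2\kappa<n\chi_0
\]
when $n$ is large. The labeling planes project to components of $\partial X_H$ that are covered by the surfaces $\wh F$, and these have total Euler characteristic at least $n\chi_0$. This proves the claim. Let $\Omega'$ be a component of $\Omega(H)$ that is not a labeling plane, and let $H'$ be its stabilizer in $H$.

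\smallskip
\emph{The group $H'$ is clean.} Suppose that $g\in H'$ is forbidden. After translating $\Omega'$ by an element of $H$, we may assume that $g$ fixes a white vertex with label $B_F$ and stabilizer $\wh G_F$. (Here we have conjugated $H$ in $G$, if necessary, to base the graph of groups at $F$.) The element $g$ translates a lift $\ell$ of some $\gamma\in\mc P$, and $\ell\subset B_F$ by \eqref{eq:one}. By (c), there is an adjacent black vertex labeled by a shield of the form $(\Pi,\mc B,\ell)$. Note that $\Pi<H$ and that all planes of $\mc B$ are labeling planes.

Join a point $x\in\Omega'$ to $gx$ by a path in $\Omega'$. The translates of this path under $\langle g\rangle$, together with the two fixed points of $g$, form a path joining the endpoints of $\ell$. Its interior lies in $\Omega'$, and so misses $\Lambda(\Pi)$ and the planes of $\mc B$. Its endpoints lie in $\Lambda(G)$, and so in no plane. They are not in $\Lambda(\Pi)$ either, by Lemma~\ref{lem:overlap}, because $\Pi$ is clean. This contradicts (S2).

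\smallskip
Finally, $H'$ is the image of the fundamental group of the component $\Omega'/H'$ of $\partial X_H$. Compress this surface into $X_H$ as far as possible. If only spheres resulted, then $X_H$ would be a handlebody, which is impossible since $H$ contains closed surface groups. So we obtain a closed orientable incompressible surface whose group is conjugate into $H'$. This group is clean, and the genus is at least two because $H$ is convex cocompact.
\end{proof}

\subsection{The topological criterion}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
If $\Gamma$ is elementary, the reduced core is empty and there is no surface subgroup. If $\Gamma$ is a lattice, the reduced core is $M$ and Theorem~\ref{th:CF} applies. So assume that $\Gamma$ is nonelementary and has infinite covolume.

Suppose that $H<\Gamma$ is closed quasi-Fuchsian. Its image in the geometrically finite group $\Gamma'$ has no parabolics, and so is convex cocompact by Theorem~\ref{th:covering}. The limit set of this image is a Jordan curve of conical limit points. By Proposition~\ref{prop:descent}, after a conjugation it lies in the limit set of $\pi_1(X)<\Gamma'$ for a component $X$ of the reduced core. If $X$ is an $I$--bundle over a closed surface, then $\pi_1(X)$ has no parabolics, since no move applies to $X$. Lemma~\ref{lem:overlap}, applied in $\Gamma'$, shows that $H\cap\pi_1(X)$ has finite index in $H$. Being a closed surface group, it also has finite index in $\pi_1(X)$. So $\pi_1(X)$ is convex cocompact in $\Gamma$, and $X$ is not degenerate.

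Conversely, let $X$ be a component of the reduced core that is not a degenerate $I$--bundle. If $X$ is an $I$--bundle over a closed surface, then $\pi_1(X)$ is geometrically finite without parabolics, and a subgroup of index at most two is closed quasi-Fuchsian.

Otherwise, let $P$ be the parabolic locus of $X$. Let $\mc P$ consist of the cores of the annuli of $P$, together with one essential simple closed curve on each component $F$ of $\partial X$ that misses $P$. If $F$ meets the frontier of $V(X)$, choose this curve to cross the frontier essentially. If not, then $F$ misses $V(X)$, because $X$ is not an $I$--bundle over a closed surface, and any curve will do.

No parabolic is the core of an essential annulus, since the annulus would be homotopic into $V(X)$ and a move would apply. If a power of an added curve were the core of an essential annulus, we could choose the annulus to have that power as a boundary component. The power would then be homotopic in $\partial X$ into $V(X)$, contrary to our choice.

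Theorem~\ref{thm:avoid} now gives a clean closed surface subgroup $H<\pi_1(X)$. It contains no parabolic of $\Gamma$. The group of every component of $\partial X\ssm P$ contains a forbidden element, so $H$ is geometrically finite by Theorem~\ref{th:covering}, applied to $\pi_1(X)$. Hence $H$ is closed quasi-Fuchsian.
\end{proof}

\subsection{The limit set criterion}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Conditions (1)--(3) are unchanged by passing to a finite index subgroup, so we may assume that $\Gamma$ is torsion-free. The limit set of a closed quasi-Fuchsian subgroup is a Jordan curve of conical limit points. So (1) implies (2), which clearly implies (3). Proposition~\ref{prop:descent}, with $\Gamma'=\Gamma$, shows that (3) implies (4). Finally, the reduced core has no degenerate $I$--bundle. This is clear for a lattice, and follows from Theorem~\ref{th:covering} otherwise. So (4) implies (1) by Theorem~\ref{thm:core}.
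\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Acylindrical manifolds}
When there are no essential disks or annuli, parabolics present no obstruction at all.

\begin{corollary}\label{cor:acyl}
Let $M$ be a compact orientable acylindrical $3$--manifold with nonabelian fundamental group. Every complete hyperbolic structure on the interior of $M$ contains a closed immersed quasi-Fuchsian surface.
\end{corollary}

\begin{proof}
Since $V(M)$ is empty, the reduced core is $M$, which is not an $I$--bundle. Apply Theorem~\ref{thm:core}.
\end{proof}

This includes the maximal cusps, where an entire pants decomposition of $\partial M$ is parabolic, as well as the structures in which every end is geometrically infinite.

\subsection{A book with three pages}
We close by showing that the move defining the reduced core may need to be repeated. Attach three $I$--bundles $V_1,V_2,V_3$ over one-holed tori to a solid torus, along parallel longitudinal annuli. The resulting manifold $M$ has three boundary components $F_{12},F_{23},F_{31}$ of genus two, and each contains a copy $b$ of the longitude. The components of $V(M)$ are the solid torus and the three $I$--bundles. For each of the following choices of curves, hyperbolization gives a geometrically finite structure whose cusps are exactly those curves.

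First choose a curve on each $F_{ij}$ that crosses $b$ essentially. No component of $V(M)$ carries a parabolic, so the reduced core is $M$. The group has a closed quasi-Fuchsian subgroup, although every boundary surface carries a parabolic.

Now keep the curve on $F_{12}$, and replace the other two by a single nonseparating curve in $V_3\cap F_{23}$. The first move deletes $V_3$ and leaves $F_{12}\times I$. The curve on $F_{12}$, which was not in the characteristic submanifold of $M$, does lie in that of $F_{12}\times I$. A second move then deletes everything. This group has no closed quasi-Fuchsian subgroup, and by Theorem~\ref{thm:limit}, every nondegenerate continuum in its limit set passes through a parabolic fixed point.

\end{document}
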